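\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\newcommand{\head}[1]{\medskip\noindent\emph{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Self-similar blowup for fractional KdV]{On self-similar blowup for the mass supercritical fractional KdV equation}
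\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fractional KdV equation $\pa_tu-\pa_xD^\alpha u+\pa_x(u^p)=0$ on the line, with $p=2$ or $p=3$, below the mass critical dispersion $\alpha_*=\frac{p-1}2$. Numerical work of Klein and Saut predicts finite time blowup in this range. We prove that it occurs for every $\alpha<\alpha_*$ close to $\alpha_*$: there are $C_c^\infty$ data for which the amplitude and the energy norm of the solution diverge in finite time at the self-similar rate. For $p=2$, this appears to be the first blowup result with $\alpha>0$. The proof builds on Li's analysis of the renormalized propagator for NLS. The extended resolvent of this propagator, evaluated at complex frequencies, yields an exact self-similar profile. Its decay in $\dot H^\sigma$, combined with a modified energy, shows that every such profile is stable up to finitely many directions, without any spectral assumption.
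\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

We study real solutions of the fractional Korteweg--de Vries equation
\begin{equation}\label{fkdv}
\pa_tu-\pa_xD^\alpha u+\pa_x(u^p)=0,\qquad u|_{t=0}=u_0,\qquad x\in\RR, \tag{fKdV}
\end{equation}
where $D=|\pa_x|$, $0<\alpha\le1$, and $p\ge2$ is an integer. For $p=2$ this is the basic model for the competition between the Burgers nonlinearity and a weak dispersion \cite{LPS}. The flow conserves the mass $\int u^2$ and the energy $\frac12\int|D^{\alpha/2}u|^2-\frac1{p+1}\int u^{p+1}$. It commutes with the scaling $u\mapsto\lambda^\kappa u(\lambda^{1+\alpha}t,\lambda x)$, which preserves the $\dot H^{s_c}$ norm, where
\[
\kappa:=\frac{\alpha}{p-1},\qquad s_c:=\frac12-\kappa .
\]
The mass is critical for $\alpha=\alpha_*:=\frac{p-1}2$. If $\alpha>\alpha_*$, the conservation laws and the Gagliardo--Nirenberg inequality bound the energy norm $H^{\alpha/2}$. Our subject is the formation of singularities in the mass supercritical range
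\[
0<\alpha<\alpha_*,\qquad\text{that is,}\qquad s_c>0 .
\]

\subsection{Wave breaking and self-similar blowup}

Known results depend on the order of the dispersion.

\head{Negative order.} For $p=2$ and $-1<\alpha<0$, the dispersive term has order less than one, and singularities form as they do for the Burgers equation \cite{CCG,Hur,OP}.

\head{Positive order.} For $\alpha>0$ the dispersive term is the leading one at high frequency, and it cannot be treated as a perturbation of a shock. When $p=2$, the equation is globally well-posed in the energy space for $\alpha>\frac67$ \cite{MPV}. Blowup theorems are available for stronger dispersion and higher powers. In the mass critical case, see Martel--Merle \cite{MM} for gKdV, Kenig--Martel--Robbiano \cite{KMR} for $\alpha$ near $2$ (blowup in fin&#105;te or infinite time), and Martel--Pilod \cite{MP} for the modified Benjamin--Ono equation $(\alpha,p)=(1,3)$. For slightly supercritical gKdV, Koch \cite{Koch} constructed self-similar profiles and Lan \cite{Lan} proved stable blowup at the self-similar rate. We know of no blowup result for \eqref{fkdv} with $p\in\{2,3\}$ and $0<\alpha<\alpha_*$.

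\head{The self-similar law.} Given $b>0$, set
\begin{equation}\label{law}
T=\frac1{(1+\alpha)b},\qquad \lambda(t)=\Big(1-\frac tT\Big)^{\frac1{1+\alpha}},\qquad x(t)=\frac{1-\lambda(t)}b .
\end{equation}
The function
\begin{equation}\label{ubar}
\bar u(t,x)=\frac1{\lambda(t)^\kappa}U\Big(\frac{x-x(t)}{\lambda(t)}\Big)
\end{equation}
solves \eqref{fkdv} exactly when the profile $U$ satisfies
\begin{equation}\label{profile}
(D^\alpha U+U-U^p)'=b\Lambda U,\qquad \Lambda:=\kappa+y\pa_y .
\end{equation}
The simulations of Klein and Saut \cite{KS} for $p=2$ lead to the following prediction; see also \cite{KSW} for $p=3$.

\medskip\noindent{\bf Conjecture} (Supercritical blowup). {\em For $0<\alpha<\alpha_*$, some smooth localized data lead to blowup at a finite time $T$ and at a finite point, on the length scale $(T-t)^{1/(1+\alpha)}$.}

\subsection{Main results}

We prove the conjecture for all $\alpha$ in an interval ending at $\alpha_*$.

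\subsubsection{Finite time blowup}

\begin{theorem}[Self-similar blowup from $C_c^\infty$ data]\label{thmA}
Let $p\in\{2,3\}$. There is $\delta_0>0$ such that for every $\alpha\in(\alpha_*-\delta_0,\alpha_*)$ there exist $b,\nu>0$, a nonzero smooth solution $U$ of \eqref{profile}, and $u_0\in C_c^\infty(\RR)$ with the following properties.
\begin{enumerate}
\item[\rm(i)] {\rm Self-similar dynamics:} With the laws \eqref{law}, the solution of \eqref{fkdv} belongs to $C([0,T),H^\infty)$ and has the form
\begin{equation}\label{decomp}
u(t,x)=\frac1{\lambda(t)^\kappa}(U+\varepsilon)\Big(t,\frac{x-x(t)}{\lambda(t)}\Big),
\end{equation}
where $\|\varepsilon(t)\|_{L^\infty}+\|\varepsilon(t)\|_{\dot H^{\alpha/2}\cap\dot H^3}\lesssim\lambda(t)^\nu$.
\item[\rm(ii)] {\rm Blowup rates:} As $t\to T$,
\[
\|u(t)\|_{L^\infty}\sim(T-t)^{-\frac\kappa{1+\alpha}},\qquad
\|u(t)\|_{\dot H^{\alpha/2}}\sim(T-t)^{-\frac{\alpha/2-s_c}{1+\alpha}} .
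\]
\item[\rm(iii)] {\rm Subcritical and critical norms:} As $t\to T$, $u(t)$ converges in $H^s$ for every $0\le s<s_c$, and $\|u(t)\|_{\dot H^{s_c}}^2/|\log(T-t)|$ has a finite positive limit.
\end{enumerate}
\end{theorem}

\noindent{\em Comments on Theorem \ref{thmA}.}

\head{1. Range of $\alpha$.} The endpoint $\alpha_*$ is sharp for blowup of the energy norm, because that norm stays bounded when $\alpha>\alpha_*$. The number $\delta_0$ is not explicit, and we do not prove the conjecture for $\alpha\le\alpha_*-\delta_0$. For those exponents, Theorem \ref{thmC} below reduces it to the existence of a profile.

\head{2. Nature of the singularity.} In wave breaking the amplitude stays bounded. Here it diverges, at the point $x(T)=1/b$. By (iii), no mass concentrates at that point.

\subsubsection{Existence and stability of profiles}

Theorem \ref{thmA} combines two independent results. Let $Q$ be the even positive ground state of the critical equation,
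\begin{equation}\label{gs}
D^{\alpha_*}Q+Q=Q^p .
\end{equation}

\begin{theorem}[Existence of profiles]\label{thmB}
Let $p\in\{2,3\}$. For every sufficiently small $s_c>0$, there are $b>0$ and a real solution $U$ of \eqref{profile} such that:
\begin{enumerate}
\item[\rm(i)] {\rm Bifurcation:} As $s_c\to0$,
\[
b=\Big(\frac{8\|Q\|_{L^2}^2}{\|Q\|_{L^1}^2}+o(1)\Big)s_c,\qquad \|U-Q\|_{W^{1,\infty}}\lesssim s_c^{5/8}.
\]
\item[\rm(ii)] {\rm Regularity and tail:} $|\hat U(\xi)|\le C_{N,\alpha}|\xi|^{\kappa-1}(1+|\xi|)^{-N}$ for all $N$, and $\xi^{1-\kappa}\hat U(\xi)$ has a limit $c_0\ne0$ as $\xi\to0^+$.
\end{enumerate}
\end{theorem}

By (ii), $U\in\dot H^s$ if and only if $s>s_c$. In particular $\bar u$ has infinite mass, and a stability statement is needed to localize it. For $0<\sigma<\frac12$ and an integer $k\ge1$, let $\cX^k$ be the real Hilbert space of functions $w$ with $\hat w\in L^1_{loc}$ and
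\[
\|w\|_k^2:=\|D^\sigma w\|_{L^2}^2+\|\pa^kw\|_{L^2}^2<\infty .
\]

\begin{theorem}[Finite-codimensional stability]\label{thmC}
Let $p\ge2$ be an integer, $0<\alpha\le1$, $0<s_c<\sigma<\frac12$ and $0<\nu<\sigma-s_c$. Suppose that $U\in\bigcap_k\cX^k$ solves \eqref{profile} for some $b>0$. Then there are a finite-dimensional space $Z\subset C_c^\infty(\RR)$ and $\delta_1,C>0$ such that the following holds. For every $v_0\in H^\infty$ with $\delta:=\|v_0-U\|_3\le\delta_1$, there is $\varphi\in Z$ with $\|\varphi\|_3\le C\delta$ such that the solution of \eqref{fkdv} with $u_0=v_0+\varphi$ exists on $[0,T)$ and has the form \eqref{decomp}, with
\[
\|\varepsilon(t)\|_3\le C\delta\,\lambda(t)^\nu .
\]
\end{theorem}

\noindent{\em Comments on Theorem \ref{thmB} and Theorem \ref{thmC}.}

\head{1. Comparison with gKdV.} The idea of bifurcating from the critical ground state, with $b$ fixed by a balance of mass, is the one used in \cite{Koch,Lan} for gKdV and in \cite{BMR} for NLS. In those works the profile equation is an ordinary differential equation, whereas \eqref{profile} is nonlocal. Lan obtains an open set of blowup data from a virial coercivity property. We use no such property, and we do not determine the dimension of $Z$.

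\head{2. Comparison with NLS.} Theorem \ref{thmC} is a quasilinear counterpart of Li's theorem for NLS \cite{Li}. Related localizations of self-similar profiles appear in \cite{MRRS,BCGS}. The device of taking the unstable directions in $C_c^\infty$ is due to Li and Zhou \cite{LZ}; see also \cite[Section 7.1]{Li}.

\subsection{The renormalized propagator}

In the variables $\tau=-\frac1b\log\lambda$ and $y=(x-x(t))/\lambda$, the linear part of \eqref{fkdv} becomes $\pa_\tau v=\cA v$, with
\[
\cA=\pa_y(D^\alpha+1)-b\Lambda .
\]
This operator plays the role of the deformed Laplacian of \cite{Li}. We borrow two ideas from that work.

\head{1. Shift of the spectrum.} The operator $\cA-bs_c$ is skew-symmetric on $L^2$, and $D^\sigma\cA=(\cA-b\sigma)D^\sigma$. So $e^{\tau\cA}$ grows in $L^2$, but decays like $e^{-b(\sigma-s_c)\tau}$ in $\dot H^\sigma$ when $\sigma>s_c$. A compact perturbation can then create only finitely many unstable modes.

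\head{2. Extended resolvent.} The resolvent of $\cA$ continues from the right half-plane across the $L^2$ spectrum, and is given by a one-sided integral in frequency, as in \cite[Section 2.2]{Li}. Equation \eqref{profile} reads $\cA U=(U^p)'$, and the continuation to the origin turns it into
\begin{equation}\label{formal}
\hat U(\xi)=-\frac ib\int_\xi^\infty\Big(\frac\eta\xi\Big)^{1-\kappa}e^{\frac ib(\phi(\eta)-\phi(\xi))}\,\widehat{U^p}(\eta)\,d\eta\quad(\xi>0),
\qquad \phi(\xi):=\xi+\frac{\xi^{1+\alpha}}{1+\alpha}.
\end{equation}

Both ideas meet an obstacle which is absent for NLS: the nonlinearity contains a derivative. The operator in \eqref{formal} loses one derivative and a factor $b^{-1}$ in Sobolev spaces. Also, the linearization at $U$ is not a bounded perturbation of $\cA$, so the Strichartz estimates of \cite{Li} have no direct analogue.

\subsection{Outline of the proofs and the paper}

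\subsubsection{Construction of the profile} Theorem \ref{thmB} is proved in Sections \ref{s2} and \ref{s3}.

\head{Step 1. Complex frequencies.} We look for $\hat U$ among functions holomorphic in a sector around $(0,\infty)$. These form an algebra for the product induced by multiplication in $y$. Rotating the path in \eqref{formal}, in the spirit of complex scaling \cite{AC}, makes the kernel decay exponentially. Both losses disappear, and the resolvent has a limit as $b\to0$.

\head{Step 2. Bifurcation.} The nondegeneracy of $Q$, due to Frank and Lenzmann \cite{FL}, reduces the problem to one real equation. We solve it by computing the flux of mass through the frequency $\xi=b^2$.

\subsubsection{Proof of stability} In Section \ref{s4} we study the linearized flow over the time needed to halve $\lambda$. A correction of the energy, of the kind used in \cite{Kwon,MPV}, shows that the highest derivative is conserved up to lower order terms. After rescaling, the flow is therefore a contraction modulo compact operators; compare \cite{Hen}. In Section \ref{s5} we iterate the nonlinear flow and select the unstable components by a Lyapunov--Perron argument. Appendix \ref{app} contains the commutator estimates.

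\subsection{Notations}

We write $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$. The $L^2$ norm and scalar product are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. We set $H^\infty=\bigcap_kH^k$ and
\[
P:=\pa_xD^\alpha,\qquad M:=(1+D^\alpha)^{-1},\qquad |a|_\cW:=\|(1+|\xi|)^2\hat a\|_{L^1}.
\]
The norm $|\cdot|_\cW$ is submultiplicative and controls $W^{2,\infty}$.

We use the classical Cauchy theory given by the energy method \cite{Saut,ABFS}. Each $u_0\in H^\infty$ has a unique maximal solution $u\in C^1([0,T_{\max}),H^\infty)$. On compact time intervals it depends continuously on $u_0$ in the topology of $H^\infty$. If $T_{\max}<\infty$, then $\|u(t)\|_{W^{1,\infty}}$ is unbounded.

\section{The extended resolvent in a sector}\label{s2}

In Sections \ref{s2} and \ref{s3} we take $p\in\{2,3\}$, $0<b\le1$ and $0<s_c\le\frac18$. Thus $\frac38\le\kappa<\frac12$ and $\frac38\le\alpha<1$. Implicit constants do not depend on $b$ or $s_c$. We write $r=|\xi|$.

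\subsection{The ground state}

We use the following result of \cite{FL}: equation \eqref{gs} has an even positive solution $Q\in H^1\cap L^1$ such that the kernel in $L^2$ of
\[
L:=D^{\alpha_*}+1-pQ^{p-1}
\]
is spanned by $Q'$. Iterating \eqref{gs} gives $Q\in H^\infty$. So all derivatives of $Q^p$ are integrable, and $\hat Q=\widehat{Q^p}/(1+|\xi|^{\alpha_*})$ is continuous and rapidly decreasing. Evaluating at $\xi=0$ gives $\int Q^p=\int Q$.

The next proof uses the parameter trick of \cite{Ang}, applied to dilations.

\begin{lemma}[Holomorphic extension]\label{lemQ}
There is $\theta\in(0,\frac\pi4]$ such that, for $1\le j\le p$, the restriction $q_j$ of $\widehat{Q^j}$ to $(0,\infty)$ extends holomorphically to $\{|\arg\xi|<2\theta\}$. In this sector $|q_j(\xi)|\lesssim(1+r)^{-4}$, and $q_j(\xi)\to\int Q^j$ as $\xi\to0$.
\end{lemma}

\begin{proof}
Let $E$ be the Banach space of even continuous $g:\RR\to\CC$ with finite norm $\sup(1+|\xi|)^4|g(\xi)|$. Convolution is a bounded bilinear map on $E$. Write $g^{[j]}=(2\pi)^{1-j}g*\dots*g$, with $j$ factors. The map
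\[
\mathcal G(z,g)=g-\frac{e^{(p-1)z}}{1+e^{\alpha_*z}|\xi|^{\alpha_*}}\,g^{[p]}
\]
is holomorphic from $\{|z|<1\}\times E$ to $E$. For real $z$, the function $g_z=\hat Q(e^z\cdot)$ depends continuously on $z$ in $E$, and $\mathcal G(z,g_z)=0$ by \eqref{gs}. Moreover
\[
\pa_g\mathcal G(0,\hat Q)=I-K,\qquad Kg=\frac p{2\pi}\,\frac{\widehat{Q^{p-1}}*g}{1+|\xi|^{\alpha_*}} .
\]
The image of the unit ball under $K$ is equicontinuous and is $O((1+|\xi|)^{-4-\alpha_*})$, so $K$ is compact. If $g=Kg$, then $g$ is the Fourier transform of an even element of $\ker L$, so $g=0$. Hence $I-K$ is invertible.

By the implicit function theorem, $z\mapsto g_z\in E$ extends holomorphically to a neighborhood of a disc $|z|\le2\theta$. So does $g_{j,z}:=e^{(j-1)z}g_z^{[j]}$, which equals $\widehat{Q^j}(e^z\cdot)$ for real $z$. For each $r>0$, the function $re^z\mapsto g_{j,z}(r)$ extends $q_j$ to $\{|\log\xi-\log r|<2\theta\}$. These extensions agree on overlaps by the identity theorem. They define $q_j$ on the sector, with $q_j(re^{i\vartheta})=g_{j,i\vartheta}(r)$, and the bound follows. Finally, $g_{j,z}(0)=\int Q^j$ for real $z$, hence for all $z$. The family $(g_{j,i\vartheta})_{|\vartheta|\le2\theta}$ is compact in $E$, hence equicontinuous at $0$. This gives the limit.
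\end{proof}

We fix this $\theta$ and set
\[
\Sigma:=\Big\{\xi\ne0:-\frac\theta2<\arg\xi<\theta\Big\},\qquad\zeta:=e^{i\theta},\qquad q:=q_1,\qquad\psi:=i\xi q .
\]
Thus $\psi$ extends $\widehat{Q'}$. Cauchy's estimate gives
\begin{equation}\label{cauchy}
|q_j(\xi)|+|\xi q_j'(\xi)|\lesssim(1+r)^{-4}\quad\text{on }\Sigma .
\end{equation}

\subsection{An algebra of holomorphic functions}

Let $\omega(r)=r^{-5/8}(1+r)^{-2}$. For $N\ge0$, let $X_N$ be the space of holomorphic functions on $\Sigma$ with
\[
\|f\|_{X_N}:=\sup_{\Sigma}\frac{(1+r)^N|f(\xi)|}{\omega(r)}<\infty,
\]
regarded as a real Banach space, and let $X=X_0$. To $f\in X$ we associate the real function $\check f$ whose Fourier transform is $f(\xi)$ for $\xi>0$ and $\overline{f(-\xi)}$ for $\xi<0$. Since $(1+r)\omega$ is integrable, $\|\check f\|_{W^{1,\infty}}\lesssim\|f\|_X$, and $\check f$ vanishes at infinity. The product $\check f\check g$ corresponds to
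\[
(f\star g)(\xi):=\frac1{2\pi}\Big[\xi\int_0^1f(t\xi)g((1-t)\xi)\,dt+\int_0^\infty\Big(f(\xi+t)\overline{g(t)}+g(\xi+t)\overline{f(t)}\Big)dt\Big].
\]
This formula defines a holomorphic function on $\Sigma$. By the identity theorem, $\star$ is commutative and associative, and $q^{\star j}=q_j$.

\begin{lemma}[Product estimates]\label{lemalg}
The product $\star$ is bounded from $X_N\times X_N$ to $X_N$. For $f,g\in X$,
\begin{align}
|(f\star g)(\xi)|&\lesssim\|f\|_X\|g\|_X\,r^{-1/4}(1+r)^{-19/8},\label{alg1}\\
|(f\star g)(\xi)|&\lesssim\|g\|_X(1+r)^{-21/8}\qquad\text{if }|f|\le(1+r)^{-4}.\label{alg2}
\end{align}
\end{lemma}

\begin{proof}
For $\xi\in\Sigma$ and $t>0$ we have $|\xi+t|\ge(r+t)/\sqrt2$. So if $\omega_1,\omega_2$ are the weights that bound $f,g$, then
\[
|(f\star g)(\xi)|\lesssim\int_\RR\omega_1(|t|)\,\omega_2(|r-t|)\,dt .
\]
For $r\le1$, this is at most $C\int|t|^{-5/8}|r-t|^{-5/8}dt=C'r^{-1/4}$, and it is $O(1)$ if one weight is bounded. For $r\ge1$, one of $|t|,|r-t|$ is at least $r/2$. The weights are decreasing and integrable, so the integral is $O(\omega_1(r/2)+\omega_2(r/2))$.
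\end{proof}

\subsection{Boundedness and the limit $b\to0$}

Let $m(\xi)=\phi'(\xi)=1+\xi^\alpha$. For $F\in X$ and $\xi\in\Sigma$, define
\begin{equation}\label{R}
RF(\xi):=-\frac{i\zeta}b\int_0^\infty\Big(\frac\eta\xi\Big)^{1-\kappa}e^{\frac ib(\phi(\eta)-\phi(\xi))}F(\eta)\,ds,\qquad\eta=\xi+s\zeta .
\end{equation}
The point $\eta$ stays in $\Sigma$. The angle between $\xi$ and $\zeta$ is less than $\frac\pi2$, so
\begin{equation}\label{eta}
|\eta|\ge\max\{r,s\}.
\end{equation}
Also $\frac\theta2<\theta+\alpha\arg\eta<\frac\pi2$. Hence, with $c=\sin\frac\theta2$,
\begin{equation}\label{phase}
\frac d{ds}\Im\phi(\eta)=\Im\big(\zeta(1+\eta^\alpha)\big)\ge c(1+|\eta|^\alpha)\ge c(1+r^\alpha).
\end{equation}

\begin{lemma}[Uniform boundedness]\label{lemR}
We have $\|RF\|_{X_{N+\alpha}}\lesssim\|F\|_{X_N}$, and $f=RF$ solves
\begin{equation}\label{ode}
bf'+b(1-\kappa)\frac f\xi+imf=iF\quad\text{on }\Sigma .
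\end{equation}
For fixed $s_c$, the map $b\mapsto R\in\mathcal L(X)$ is norm continuous on $(0,1]$.
\end{lemma}

\begin{proof}
Since $1-\kappa\le\frac58$, the function $r^{1-\kappa}\omega(r)(1+r)^{-N}$ is decreasing. By \eqref{eta} and \eqref{phase},
\[
|RF(\xi)|\le\|F\|_{X_N}\frac{\omega(r)}{(1+r)^N}\cdot\frac1b\int_0^\infty e^{-cs(1+r^\alpha)/b}ds
=\frac{\|F\|_{X_N}\,\omega(r)}{c(1+r)^N(1+r^\alpha)} .
\]
The integral \eqref{R} converges locally uniformly, so $RF$ is holomorphic. With $G=\xi^{1-\kappa}e^{i\phi/b}F$ we have $\xi^{1-\kappa}e^{i\phi/b}f=-\frac{i\zeta}b\int_0^\infty G(\xi+s\zeta)\,ds$. Differentiating gives
\begin{equation}\label{ode2}
\big(\xi^{1-\kappa}e^{i\phi/b}f\big)'=\frac ib\,\xi^{1-\kappa}e^{i\phi/b}F,
\end{equation}
which is \eqref{ode}. Finally, put $\Delta=\phi(\eta)-\phi(\xi)$. By \eqref{phase}, $|\Delta|\le c^{-1}\Im\Delta$, so $|\pa_b(b^{-1}e^{i\Delta/b})|\lesssim b^{-2}e^{-\Im\Delta/(2b)}$. The first estimate then gives $\|\pa_bR\|_{\mathcal L(X)}\lesssim b^{-1}$.
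\end{proof}

Let $R_*$ be multiplication by $(1+\xi^{\alpha_*})^{-1}$, and let $Bw=p\,q_{p-1}\star w$. Then \eqref{gs} reads $q=R_*q_p$.

\begin{lemma}[Limit of the resolvent]\label{lemlim}
The operator $R_*B$ is compact on $X$. As $(b,s_c)\to(0,0)$, we have $\|(R-R_*)B\|_{\mathcal L(X)}\to0$ and
\[
\|(R-R_*)q_p\|_X+\|(R-R_*)\psi\|_X\lesssim b^{5/8}+s_c .
\]
\end{lemma}

\begin{proof}
\step{Step 1. Regular sources.} We claim that
\begin{equation}\label{reg}
|F|\le(1+r)^{-21/8},\quad|\xi F'|\le(1+r)^{-13/8}\quad\Longrightarrow\quad\|(R-R_*)F\|_X\lesssim b^{5/8}+s_c .
\end{equation}
By \eqref{cauchy}, this applies to fixed multiples of $q_p$ and $\psi$. An integration by parts in \eqref{R} gives
\[
RF(\xi)-\frac{F(\xi)}{m(\xi)}=\zeta\,\xi^{\kappa-1}\int_0^\infty e^{\frac ib(\phi(\eta)-\phi(\xi))}\,\pa_\eta\Big(\frac{\eta^{1-\kappa}F}m\Big)ds .
\]
On $\Sigma$ we have $|m|\ge\max\{1,r^\alpha\}$ and $|\xi m'|\le|m|$. So the right side is bounded by
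\[
Cr^{\kappa-1}(1+r)^{-13/8}\int_0^\infty e^{-cs/b}|\eta|^{-\kappa}\,ds .
\]
For $r\ge1$ we use $|\eta|^{-\kappa}\le r^{-\kappa}$ and obtain $O(b\,\omega(r))$. For $r\le1$ we use $|\eta|^{-\kappa}\le r^{3/8-\kappa}s^{-3/8}$ and obtain $O(b^{5/8}\omega(r))$. Moreover, $\pa_\alpha(1/m)=-\xi^\alpha\log\xi/m^2$ is bounded on $\Sigma$ for $\frac38\le\alpha\le1$. Hence $|1/m-(1+\xi^{\alpha_*})^{-1}|\lesssim s_c$, and \eqref{reg} follows.

\step{Step 2. Approximation of $B$.} For $0<h\le1$, let $\tilde q=q_{p-1}(\cdot+h)$ and $B_hw=p\,\tilde q\star w$. By \eqref{cauchy}, $|\tilde q|+h|\tilde q'|\lesssim(1+r)^{-4}$, and $\tilde q\to q_{p-1}$ in $X$ as $h\to0$. So $B_h\to B$ in $\mathcal L(X)$. The function $\tilde q(|\cdot|)$ is real, even and Lipschitz on $\RR$. Differentiating the convolution on the real axis gives
\[
(\tilde q\star w)'=-i\big((i\tilde q')\star w\big),
\]
and this identity extends to $\Sigma$. By \eqref{alg2},
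\begin{equation}\label{Bh}
|B_hw|+|(B_hw)'|\le C_h\|w\|_X(1+r)^{-21/8}.
\end{equation}
Lemma \ref{lemR} and \eqref{reg} now give
\[
\|(R-R_*)B\|_{\mathcal L(X)}\lesssim\|B-B_h\|_{\mathcal L(X)}+C_h(b^{5/8}+s_c),
\]
which proves the convergence. By \eqref{Bh}, the image of the unit ball under $R_*B_h$ is equicontinuous on bounded subsets of $\overline\Sigma$ and is $O((1+r)^{-21/8-\alpha_*})$. So $R_*B_h$ is compact, and so is its norm limit $R_*B$.
\end{proof}

\section{Construction of the self-similar profile}\label{s3}

We solve $f=R(f^{\star p})$ near $q$. Because $L$ has a kernel, we first allow an error in the direction $\psi$.

\subsection{Lyapunov--Schmidt reduction}

\begin{proposition}\label{propLS}
For all sufficiently small $b,s_c>0$ there are $w\in X$ and $\mu\in\RR$, continuous in $b$, such that $f=q+w$ solves
\begin{equation}\label{LS}
f=R(f^{\star p}+\mu\psi),\qquad\|w\|_X+|\mu|\lesssim b^{5/8}+s_c .
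\end{equation}
\end{proposition}

\begin{proof}
Let $\ell(w)=\Re\int_0^\infty w\bar\psi\,d\xi$. On $X\times\RR$, define
\[
\cT(w,\mu)=\big(w-RBw-\mu R\psi,\ \ell(w)\big),
\]
and define $\cT_*$ in the same way with $R_*$ in place of $R$. By Lemma \ref{lemlim}, $\cT_*$ is a compact perturbation of the identity. Suppose $\cT_*(w,\mu)=0$. Then $|w|\lesssim(1+r)^{-21/8}$ by \eqref{alg2}, so $\check w\in H^2$. The equations read $L\check w=\mu Q'$ and $\la\check w,Q'\ra=0$. Pairing the first with $Q'$ gives $\mu=0$, and then $\check w=0$ by nondegeneracy. So $\cT_*$ is invertible. By Lemma \ref{lemlim}, $\cT^{-1}$ exists and is uniformly bounded for small $b,s_c$.

Let $\cN(w)=(q+w)^{\star p}-q_p-Bw$. Since $q=R_*q_p$, it suffices to solve
\[
(w,\mu)=\cT^{-1}\big((R-R_*)q_p+R\cN(w),\ 0\big).
\]
On the unit ball of $X$ we have $\|\cN(w)-\cN(\tilde w)\|_X\lesssim(\|w\|_X+\|\tilde w\|_X)\|w-\tilde w\|_X$. So the right side is a uniform contraction on a small fixed ball. Lemma \ref{lemlim} gives the bound on the fixed point, and Lemma \ref{lemR} gives its continuity in $b$.
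\end{proof}

\subsection{The bifurcation equation}

Set $\beta_*=8\|Q\|^2/\|Q\|_{L^1}^2$. From now on,
\begin{equation}\label{regime}
b=\beta s_c,\qquad\tfrac12\beta_*\le\beta\le2\beta_*,
\end{equation}
and $o(1)$ refers to the limit $s_c\to0$, uniformly in $\beta$. In particular $\|w\|_X+|\mu|\lesssim b^{5/8}$.

\begin{lemma}[Low frequency tail]\label{lemtail}
Uniformly for $0<\xi\le b^2$,
\[
\xi^{1-\kappa}|f(\xi)|=b^{1-\kappa}\Big(\frac{\sqrt\pi}2\|Q\|_{L^1}+o(1)\Big).
\]
\end{lemma}

\begin{proof}
Let $F=f^{\star p}+\mu\psi$. The substitution $s=bt$ in \eqref{R} gives
\[
b^{\kappa-1}\xi^{1-\kappa}f(\xi)=-i\zeta\int_0^\infty\Big(\frac\eta b\Big)^{1-\kappa}e^{\frac ib(\phi(\eta)-\phi(\xi))}F(\eta)\,dt,\qquad\eta=\xi+bt\zeta .
\]
By \eqref{alg1}, \eqref{alg2} and $|\eta|\ge bt$,
\[
|F(\eta)-q_p(\eta)|=|Bw+\cN(w)+\mu\psi|\lesssim b^{5/8}+b^{5/4}|\eta|^{-1/4}\le b^{5/8}+b\,t^{-1/4}.
\]
Fix $t>0$ and let $s_c\to0$. Then $\eta/b\to t\zeta$, $(\phi(\eta)-\phi(\xi))/b\to t\zeta$ and $1-\kappa\to\frac12$. By Lemma \ref{lemQ}, $F(\eta)\to\int Q^p=\|Q\|_{L^1}$. The integrand is dominated by $C(1+t)(1+t^{-1/4})e^{-ct}$. So the right side converges to
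\[
-i\zeta\|Q\|_{L^1}\int_0^\infty(t\zeta)^{1/2}e^{it\zeta}dt,
\]
whose modulus is $\Gamma(\frac32)\|Q\|_{L^1}$. The argument applies along every sequence of admissible $(s_c,\beta,\xi)$ with $s_c\to0$, which gives the uniformity.
\end{proof}

\begin{lemma}[Mass balance]\label{lemmass}
We have
\[
\big(\|Q'\|^2+o(1)\big)\mu=\frac{bs_c}8\|Q\|_{L^1}^2\big(\beta-\beta_*+o(1)\big).
\]
\end{lemma}

\begin{proof}
Let $G=f^{\star p}$. On $(0,\infty)$, multiply \eqref{ode} by $\xi\bar f$ and take the real part:
\begin{equation}\label{flux}
\frac b2\big(\xi|f|^2\big)'+bs_c|f|^2=\Re(i\xi G\bar f)-\mu\,\xi^2q\Re f .
\end{equation}
The functions $\check f^{\,p}$ and $\check f'$ belong to $L^2$, the first by \eqref{alg1}. Since $\check f$ vanishes at infinity, $\int\check f^{\,p}\check f'=0$. By Plancherel's theorem, this says $\Re\int_0^\infty i\xi G\bar f\,d\xi=0$. Therefore
\[
\Big|\Re\int_{b^2}^\infty i\xi G\bar f\,d\xi\Big|\lesssim\int_0^{b^2}\xi^{1-\frac14-\frac58}d\xi\lesssim b^{9/4}=o(b^2).
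\]
Next, $\int_{b^2}^\infty|w|^2\lesssim b^{5/4}(b^2)^{-1/4}=b^{3/4}$. Hence
\[
\int_{b^2}^\infty|f|^2=\pi\|Q\|^2+o(1),\qquad\int_{b^2}^\infty\xi^2q\Re f=\pi\|Q'\|^2+o(1).
\]
By Lemma \ref{lemtail}, and since $b^{-2s_c}\to1$,
\[
b^2|f(b^2)|^2=b^{1-2s_c}\Big(\frac\pi4\|Q\|_{L^1}^2+o(1)\Big)=b\Big(\frac\pi4\|Q\|_{L^1}^2+o(1)\Big).
\]
Integrating \eqref{flux} over $(b^2,\infty)$, we obtain
\[
\big(\pi\|Q'\|^2+o(1)\big)\mu=\frac\pi8b^2\|Q\|_{L^1}^2-\pi bs_c\|Q\|^2+o(b^2),
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $s_c$ be small. By Lemma \ref{lemmass}, $\mu$ has opposite signs at the two ends of the range \eqref{regime}. Since $\mu$ is continuous in $b$, it vanishes for some $\beta$, and necessarily $\beta=\beta_*+o(1)$. For this value of $b$ we have $f=R(f^{\star p})$. Set $U=\check f$. Then (i) follows from \eqref{LS}.

If $f\in X_N$, then $f\in X_{N+\alpha}$ by Lemmas \ref{lemalg} and \ref{lemR}. So $f\in X_N$ for all $N$. By \eqref{alg1}, the right side of \eqref{ode2} is bounded near $\xi=0$. Hence $\xi^{1-\kappa}f(\xi)$ has a limit $c_0$, and $c_0\ne0$ by Lemma \ref{lemtail}. This proves (ii).

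Finally, \eqref{ode} and its complex conjugate give
\[
i\xi\big((1+|\xi|^\alpha)\hat U-\widehat{U^p}\big)=b\big(\kappa\hat U-(\xi\hat U)'\big)\qquad\text{for }\xi\ne0 .
\]
The function $\xi\hat U$ is continuous at $0$, so this identity holds on $\RR$ in the sense of distributions. It is the Fourier transform of \eqref{profile}.
\end{proof}

\section{Spectral analysis of the linearized flow}\label{s4}

In this section and in Sections \ref{s51}--\ref{s52}, we work under the hypotheses of Theorem \ref{thmC}. Constants may depend on $p,\alpha,\sigma,\nu,b$ and $U$.

\subsection{Preliminaries}

Since $0<\sigma<\frac12$, we have $\|\hat w\|_{L^1}\lesssim\|w\|_1$. So elements of $\cX^k$ are continuous and vanish at infinity. Comparing weights on the Fourier side, we get
\begin{gather}
\|w\|_{L^\infty}+\|w'\|_{H^{k-1}}\lesssim\|w\|_k\lesssim\|w\|_{H^k},\qquad|w|_\cW\lesssim\|w\|_3,\label{emb}\\
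\|M\pa^kw\|+\|w\|_{k-1}\le\epsilon\|\pa^kw\|+C_\epsilon\|D^\sigma w\|\qquad(k\ge2,\ \epsilon>0).\label{interp}
\end{gather}
Cutting off low frequencies shows that $H^k$ is dense in $\cX^k$, and hence so is $C_c^\infty$. In the Leibniz formula, put the factor with the most derivatives in $L^2$ and the others in $L^\infty$. This gives
\begin{equation}\label{prod}
\|(w_1\cdots w_j)'\|_{H^{k-1}}\lesssim\|w_1\|_k\cdots\|w_j\|_k .
\end{equation}

The solution $\bar u$ of \eqref{ubar} is continuous in time with values in every $\cX^k$. By the equation, it is then $C^1$ in the same spaces. Let $t_1$ be the time at which $\lambda(t_1)=\frac12$, and set
\[
V:=p\bar u^{p-1},\qquad\cD w(y):=2^{-\kappa}w\big(x(t_1)+\tfrac y2\big).
\]
On $[0,t_1]$, the functions $V$ and $\pa_tV$ are bounded in $\cW$, and $V'$ is bounded in every $H^k$. Moreover,
\begin{equation}\label{scal}
\cD\bar u(t_1)=U,\qquad\|D^s\cD w\|=2^{-(s-s_c)}\|D^sw\| .
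\end{equation}
The second identity is the shift of the spectrum, written in discrete time.

\subsection{A modified energy}

The usual energy estimate for $k$ derivatives contains the term $-(2k+1)\int V'(\pa^kw)^2$. It is not small compared with the gain from rescaling. The next lemma removes it, and uses $\alpha>0$ in an essential way.

\begin{lemma}[Highest order estimate]\label{lemE}
Let $k\ge2$ and $t'\le t_1$. Let $g\in C^1([0,t'],H^\infty)$ be a real solution of
\begin{equation}\label{geq}
\pa_tg=Pg-ag'-(k+1)V'g+\rho,
\end{equation}
where $a$ is real and $|a(t)|_\cW\le A$. Then, with constants depending on $k$ and $A$,
\begin{gather}
\frac d{dt}\|g\|^2\lesssim\|g\|\big(\|g\|+\|\rho\|\big),\label{E1}\\
\|g(t')\|^2\le\|g(0)\|^2+C\sup_{[0,t']}\|g\|\big(\|Mg\|+\|\rho\|+|a-V|_\cW\|g\|\big).\label{E2}
\end{gather}
\end{lemma}

\begin{proof}
Since $P$ is skew-symmetric,
\begin{equation}\label{E3}
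\frac d{dt}\|g\|^2=-(2k+1)\la V'g,g\ra+\la(a-V)'g,g\ra+2\la\rho,g\ra .
\end{equation}
This gives \eqref{E1}. Now let $J=\la Vg,Mg\ra$, so that $|J|\lesssim\|g\|\|Mg\|$ and
\[
J'=\la(\pa_tV)g,Mg\ra+\la V\pa_tg,Mg\ra+\la Vg,M\pa_tg\ra .
\]
The first term is $O(\|g\|\|Mg\|)$. In the other two we insert \eqref{geq}. By \eqref{com2} and $D^\alpha M=1-M$, the dispersive term contributes
\[
\la VPg,Mg\ra+\la Vg,MPg\ra=-\la[P,V]g,Mg\ra=-(1+\alpha)\la V'g,g\ra+O(\|g\|\|Mg\|).
\]
By \eqref{com1}, the transport term contributes
\[
-\la Vag',Mg\ra-\la Vg,M(ag')\ra=\la(Va)'g,Mg\ra-\la Vg,[M,a]g'\ra=O(\|g\|\|Mg\|).
\]
The term $-(k+1)V'g$ contributes $O(\|g\|\|Mg\|)$, again by \eqref{com1}, and $\rho$ contributes $O(\|g\|\|\rho\|)$. So the first term on the right of \eqref{E3} cancels in the derivative of
\[
\|g\|^2-\frac{2k+1}{1+\alpha}J .
\]
Integrating in time gives \eqref{E2}.
\end{proof}

\subsection{Finiteness of the unstable spectrum}

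Consider the linearized equation on $[0,t_1]$,
\begin{equation}\label{lin}
\pa_tw=Pw-(Vw)'+F .
\end{equation}
Suppose that $w$ is $C^1$ in time with values in every $\cX^j$, and let $k\ge2$. Then $g=\pa^kw$ solves \eqref{geq} with $a=V$ and
\begin{equation}\label{rho}
\rho=\pa^kF-\sum_{j=2}^{k+1}\binom{k+1}jV^{(j)}\pa^{k+1-j}w,\qquad\|\rho\|\lesssim\|\pa^kF\|+\|w\|_{k-1}.
\end{equation}
By \eqref{prod} we also have $\|D^\sigma(Vw)'\|\lesssim\|w\|_2$. Together with \eqref{E1} and Gronwall's lemma, this yields
\begin{equation}\label{linest}
\sup_{[0,t_1]}\|w\|_k\lesssim\|w(0)\|_k+\int_0^{t_1}\|F\|_k\,dt .
\end{equation}
When $F=0$ and $w(0)\in H^\infty$, the energy method gives a unique solution in $C^1([0,t_1],H^\infty)$. By \eqref{linest} and density, the solution operator $\Omega(t)$ extends to every $\cX^k$ with $k\ge2$, with bounds uniform in $t$. If $w(0)$ lies in every $\cX^k$, then $\Omega(t)w(0)$ is $C^1$ in time with values in each of them. We define
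\[
S:=\cD\,\Omega(t_1),\qquad\varrho_0:=2^{-(\sigma-s_c)}\in(2^{-1/2},1).
\]

\begin{proposition}[Essential spectral radius]\label{propS}
The spectrum of $S$ on the complexification of $\cX^2$ consists, in $\{|z|>\varrho_0\}$, of isolated eigenvalues of finite algebraic multiplicity.
\end{proposition}

\begin{proof}
\step{Step 1. Low regularity.} Let $h_n\rightharpoonup0$ weakly in $\cX^2$, and let $w_n(t)=\Omega(t)h_n$. For each $t$, $w_n(t)\rightharpoonup0$ in $\cX^2$. So $w_n(t)\to0$ pointwise and boundedly, and $w_n'(t)\to0$ in $L^2_{loc}$ while staying bounded in $L^2$. Since $V'(t)\in L^2$ and $V(t)$ vanishes at infinity, $(Vw_n)'(t)\to0$ in $L^2$. This sequence is bounded in $H^1$ by \eqref{prod}, so it also tends to $0$ in $\dot H^\sigma$. The group $e^{tP}$ is isometric on $\dot H^\sigma$. Duhamel's formula and dominated convergence give
\begin{equation}\label{low}
\sup_{[0,t_1]}\|D^\sigma w_n\|\le\|D^\sigma h_n\|+o(1).
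\end{equation}

\step{Step 2. High regularity.} For smooth data $h$ and $w=\Omega(t)h$, we combine \eqref{E2}, \eqref{rho} and \eqref{interp}:
\[
\|\pa^2w(t_1)\|^2\le\|\pa^2h\|^2+\epsilon\sup\|\pa^2w\|^2+C_\epsilon\sup\|D^\sigma w\|^2 .
\]
Using \eqref{linest} and fixing $\epsilon$ small, we get
\[
\|\pa^2w(t_1)\|^2\le2\|\pa^2h\|^2+C\sup\|D^\sigma w\|^2 .
\]
By density this holds for all $h\in\cX^2$. Since $2-s_c>\frac32$, \eqref{scal} and \eqref{low} give
\begin{align*}
\|D^\sigma Sh_n\|^2&\le\varrho_0^2\|D^\sigma h_n\|^2+o(1),\\
\|\pa^2Sh_n\|^2&\le\tfrac14\|\pa^2h_n\|^2+C\|D^\sigma h_n\|^2+o(1).
\end{align*}

\step{Step 3. Conclusion.} Let $\varrho_0<\varrho_1<\varrho_2$. Give $\cX^2$ the equivalent Hilbert norm $N(w)^2=K\|D^\sigma w\|^2+\|\pa^2w\|^2$, with $K$ so large that $\varrho_0^2+C/K\le\varrho_1^2$. Then $\limsup N(Sh_n)\le\varrho_1$ for every weakly null sequence of unit vectors. Let $\Pi_n$ be the orthogonal projection on the first $n$ vectors of an orthonormal basis. Unit vectors $h_n\in\ker\Pi_n$ converge weakly to $0$. So $S(I-\Pi_n)$ has norm at most $\varrho_2$ for large $n$.

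Thus $S$ is the sum of an operator of finite rank and an operator of norm at most $\varrho_2$. The analytic Fredholm theorem \cite[Theorem VI.14]{RS} gives the claim in $\{|z|>\varrho_2\}$. Since $\varrho_2>\varrho_0$ is arbitrary, the proof is complete.
\end{proof}

After increasing $\nu$ slightly, we may assume that $S$ has no spectrum on the circle of radius
\[
\varrho:=2^{-\nu}\in(\varrho_0,1).
\]
The Riesz projection $\pi_u$ associated with $\{|z|>\varrho\}$ is real and has finite rank. Let $\cX_u$ be its range, $\cX_s$ its kernel, and $S_u=S|_{\cX_u}$. For some $\varrho_-<\varrho<\varrho_+$ and all $n\ge0$,
\begin{equation}\label{dich}
\|S^n|_{\cX_s}\|_{\mathcal L(\cX^2)}\lesssim\varrho_-^n,\qquad\|S_u^{-n}\|_{\mathcal L(\cX_u)}\lesssim\varrho_+^{-n}.
\end{equation}
The space $\pi_u(C_c^\infty)$ is dense in the finite-dimensional space $\cX_u$, so it equals $\cX_u$. We choose a linear map $\iota:\cX_u\to C_c^\infty$ with $\pi_u\iota=I$, and set
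\[
Z:=\iota(\cX_u),\qquad\pi_s:=I-\iota\pi_u .
\]
Then $\pi_s$ is the projection on $\cX_s$ along $Z$.

\section{Nonlinear stability and blowup}\label{s5}

\subsection{One step of the renormalized flow}\label{s51}

\begin{lemma}\label{lemstep}
There is $\epsilon_1>0$ such that the following holds. Let $U+w_0\in H^\infty$ and $\|w_0\|_3\le\epsilon_1$. Then the solution $u$ with data $U+w_0$ exists on $[0,t_1]$, and $w=u-\bar u$ satisfies $\sup\|w\|_3\lesssim\|w_0\|_3$. Moreover, $\Phi(w_0):=\cD w(t_1)$ satisfies $U+\Phi(w_0)\in H^\infty$ and
\begin{align}
\|\Phi(w_0)-Sw_0\|_2&\lesssim\|w_0\|_3^2,\label{step1}\\
\|\pa^3\Phi(w_0)\|&\le\tfrac14\|\pa^3w_0\|+C\|w_0\|_2.\label{step2}
\end{align}
\end{lemma}

\begin{proof}
The difference $w$ solves \eqref{lin} with
\[
F=-\cN',\qquad\cN=\sum_{j=2}^p\binom pj\bar u^{p-j}w^j .
\]
Consider a time interval on which $\|w\|_3\le1$. By \eqref{prod}, $\|F\|_2\lesssim\|w\|_3^2$. Let $a=pu^{p-1}$, so that $|a-V|_\cW\lesssim\|w\|_3$. In $\pa^4\cN$, the terms in which all four derivatives fall on one factor $w$ add up to $(a-V)\pa^4w$. By \eqref{emb}, the other terms are $O(\|w\|_3^2)$ in $L^2$. So $g=\pa^3w$ solves \eqref{geq} with $k=3$, this coefficient $a$, and
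\[
\|\rho\|\lesssim\|w\|_2+\|w\|_3^2 .
\]
By \eqref{E1} and \eqref{prod}, $\frac d{dt}\|w\|_3^2\lesssim\|w\|_3^2$. For small $\epsilon_1$, a continuity argument gives $\|w\|_3\lesssim\|w_0\|_3$ for as long as $u$ exists in $[0,t_1]$. This bounds $u$ in $W^{1,\infty}$, so $u$ exists on all of $[0,t_1]$. By \eqref{scal}, $U+\Phi(w_0)=\cD u(t_1)\in H^\infty$.

Applying \eqref{linest} with $k=2$ to $w-\Omega(t)w_0$ gives \eqref{step1}. It also gives
\[
\sup\|w\|_2\lesssim\|w_0\|_2+\epsilon_1\|w_0\|_3 .
\]
Finally, \eqref{E2} and \eqref{interp} yield
\[
\|\pa^3w(t_1)\|^2\le\|\pa^3w_0\|^2+C(\epsilon+\epsilon_1)\|w_0\|_3^2+C_\epsilon\big(\|w_0\|_2^2+\epsilon_1^2\|w_0\|_3^2\big).
\]
We choose $\epsilon$ small, and then $\epsilon_1$ small. The right side is then at most $2\|\pa^3w_0\|^2+C\|w_0\|_2^2$. Since $3-s_c>\frac52$, \eqref{scal} gives \eqref{step2}.
\end{proof}

\subsection{Finite-codimensional stability}\label{s52}

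\begin{proof}[Proof of Theorem \ref{thmC}]
\step{Step 1. Orbits with prescribed unstable part.} Let $\mathcal K$ be the set of sequences $e=(e_n)_{n\ge0}$ in $\cX_u$ with $\|e_n\|_2\le\delta\varrho^n$. It is convex, and compact for the product topology. For $e\in\mathcal K$, define
\begin{equation}\label{orbit}
w_0=\pi_s(v_0-U)+\iota e_0,\qquad w_{n+1}=\pi_s\Phi(w_n)+\iota e_{n+1}.
\end{equation}
Then $\pi_uw_n=e_n$. Also $U+w_n\in H^\infty$, because $w_0-(v_0-U)$ and $w_{n+1}-\Phi(w_n)$ belong to $Z$. We claim that there is $A$ such that, for small $\delta$, the sequence is well defined and
\begin{equation}\label{boot}
\|w_n\|_3\le A\delta\varrho^n\qquad\text{for all }n\ge0 .
\end{equation}
This holds for $n=0$ if $A$ is large. Assume it for all $j<n$, and take $\delta$ so small that $A\delta\le\epsilon_1$ and $A^2\delta\le1$. In the rest of this step, constants are independent of $A$ and $n$.

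Put $\mathcal R_j=\Phi(w_j)-Sw_j$. By \eqref{step1}, $\|\mathcal R_j\|_2\lesssim\delta\varrho^j$ for $j<n$. Since $\cX_s$ is invariant under $S$,
\[
\pi_sw_{j+1}=S\pi_sw_j+\pi_s(S\iota e_j+\mathcal R_j).
\]
By \eqref{dich}, for $l\le n$,
\[
\|w_l\|_2\lesssim\delta\varrho^l+\sum_{j<l}\varrho_-^{l-1-j}\delta\varrho^j\lesssim\delta\varrho^l .
\]
It follows that $w_{j+1}-\Phi(w_j)=\iota(e_{j+1}-\pi_u\Phi(w_j))$ is $O(\delta\varrho^j)$ in $\cX^3$ for $j<n$. So \eqref{step2} gives
\[
\|\pa^3w_{j+1}\|\le\tfrac14\|\pa^3w_j\|+C\delta\varrho^j .
\]
As $\varrho>\frac12$, we conclude that $\|w_n\|_3\le C'\delta\varrho^n$. Choosing $A\ge C'$ proves \eqref{boot}.

\step{Step 2. Choice of the unstable part.} Define
\[
\Gamma(e)_n=-\sum_{j\ge n}S_u^{\,n-1-j}\pi_u\mathcal R_j .
\]
By \eqref{step1}, \eqref{boot} and \eqref{dich}, $\|\Gamma(e)_n\|_2\lesssim A^2\delta^2\varrho^{2n}$. So $\Gamma$ maps $\mathcal K$ into itself when $\delta$ is small. Each $\mathcal R_j$ depends only on $e_0,\dots,e_j$, and does so continuously, by the continuity of the flow in $H^\infty$. The series converges uniformly on $\mathcal K$. Hence $\Gamma$ is continuous, and it has a fixed point $e$ by the Schauder--Tychonoff theorem. For this sequence,
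\[
e_{n+1}=S_ue_n+\pi_u\mathcal R_n=\pi_u\Phi(w_n),
\]
so \eqref{orbit} becomes $w_{n+1}=\Phi(w_n)$.

\step{Step 3. Return to the original variables.} We have $U+w_0=v_0+\varphi$, where $\varphi=\iota(e_0-\pi_u(v_0-U))\in Z$ and $\|\varphi\|_3\lesssim\delta$. Let $u_n$ be the solution on $[0,t_1]$ with data $U+w_n$, and define $t_n$ by $\lambda(t_n)=2^{-n}$. For $t_n\le t\le t_{n+1}$, set
\[
u(t,x)=2^{n\kappa}u_n\big(2^{n(1+\alpha)}(t-t_n),\,2^n(x-x(t_n))\big).
\]
The relation $w_{n+1}=\Phi(w_n)$ says that these pieces match at $t_{n+1}$. So $u$ is the solution on $[0,T)$ with data $v_0+\varphi$. By \eqref{law}, $\bar u$ satisfies the same formula with $\bar u$ in place of $u_n$. Lemma \ref{lemstep} and \eqref{boot} therefore give \eqref{decomp}, with $\|\varepsilon(t)\|_3\lesssim\delta\varrho^n\lesssim\delta\lambda(t)^\nu$ on $[t_n,t_{n+1}]$.
\end{proof}

\subsection{Blowup from compactly supported data}

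\begin{proof}[Proof of Theorem \ref{thmA}]
Let $b,U$ be given by Theorem \ref{thmB}, and take $\sigma=\frac\alpha2$. For $\alpha$ close to $\alpha_*$ we have $s_c<\sigma<\frac12$, and $U\in\bigcap_k\cX^k$ by Theorem \ref{thmB}(ii). Fix $\nu\in(0,\sigma-s_c)$. By density, there is $v_0\in C_c^\infty$ with $\|v_0-U\|_3\le\delta_1$. Theorem \ref{thmC} gives $u_0=v_0+\varphi\in C_c^\infty$ satisfying (i). Since $U\ne0$, (ii) follows by scaling.

For $0\le s\le2$, \eqref{prod} and scaling give
\[
\|D^s\pa_x(u^p)\|\lesssim\lambda^{s_c-s-1-\alpha},\qquad\|D^s\pa_x(u^p-\bar u^p)\|\lesssim\lambda^{s_c+\nu-s-1-\alpha}.
\]
Since $dt=-b^{-1}\lambda^\alpha d\lambda$, the first quantity is integrable on $[0,T)$ when $s<s_c$. By Duhamel's formula, $u(t)$ converges in $H^s$ for these $s$.

The second quantity is integrable for $s=s_c+\frac\nu2$, and $u_0-U\in\dot H^s$ for this $s$. So $u-\bar u$ stays bounded in $\dot H^s$. It follows that the frequencies $|\xi|\ge1$ of $u-\bar u$ stay bounded in $\dot H^{s_c}$. The frequencies $|\xi|\le1$ of $u$ are controlled by the mass. Finally, by Theorem \ref{thmB}(ii),
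\[
\frac1{2\pi}\int_{|\xi|\ge1}|\xi|^{2s_c}|\hat{\bar u}(t,\xi)|^2d\xi=\frac1\pi\int_{\lambda(t)}^\infty\xi^{2s_c}|\hat U(\xi)|^2d\xi=\Big(\frac{|c_0|^2}\pi+o(1)\Big)|\log\lambda(t)| .
\]
Hence $\|u(t)\|_{\dot H^{s_c}}^2/|\log(T-t)|\to|c_0|^2/(\pi(1+\alpha))$, which proves (iii).
\end{proof}

\appendix

\section{Commutator estimates}\label{app}

\begin{lemma}
Let $0<\alpha\le1$, $|a|_\cW<\infty$ and $g\in H^\infty$. Then
\begin{gather}
\|M(ag)\|+\|[M,a]g'\|\lesssim|a|_\cW\|Mg\|,\label{com1}\\
\|[P,a]g-(1+\alpha)D^\alpha(a'g)\|\lesssim|a|_\cW\|g\|.\label{com2}
\end{gather}
\end{lemma}

\begin{proof}
On the Fourier side, each expression has the form $\frac1{2\pi}\int k(\xi,\eta)\hat a(\xi-\eta)\hat g(\eta)\,d\eta$. Write $M(\xi)=(1+|\xi|^\alpha)^{-1}$. By Young's inequality, it is enough to bound $|k|$ by $C(1+|\xi-\eta|)^2M(\eta)$ for \eqref{com1}, and by $C(1+|\xi-\eta|)^2$ for \eqref{com2}.

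For $M(ag)$ we have $k=M(\xi)\le(1+|\xi-\eta|^\alpha)M(\eta)$.

For $[M,a]g'$ we have $k=i\eta(M(\xi)-M(\eta))$. If $|\xi-\eta|\le\frac12|\eta|$, the bound $|\xi M'(\xi)|\le M(\xi)$ gives $|k|\lesssim|\xi-\eta|M(\eta)$. Otherwise $|k|\le|\eta|\le2|\xi-\eta|$ and $1\lesssim(1+|\xi-\eta|^\alpha)M(\eta)$.

For \eqref{com2} we have
\[
k=i\big(\xi|\xi|^\alpha-\eta|\eta|^\alpha-(1+\alpha)|\xi|^\alpha(\xi-\eta)\big).
\]
The derivative of $\xi|\xi|^\alpha$ is $(1+\alpha)|\xi|^\alpha$, which is H\"older continuous of exponent $\alpha$. So $|k|\le|\xi-\eta|^{1+\alpha}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABFS} L. Abdelouhab, J. L. Bona, M. Felland, J.-C. Saut, Nonlocal models for nonlinear, dispersive waves, \emph{Phys. D} 40 (1989).

\bibitem{AC} J. Aguilar, J. M. Combes, A class of analytic perturbations for one-body Schr\"odinger Hamiltonians, \emph{Comm. Math. Phys.} 22 (1971).

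\bibitem{Ang} S. B. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem{BMR} Y. Bahri, Y. Martel, P. Rapha\"el, Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations, \emph{Ann. Henri Poincar\'e} 22 (2021).

\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, J. Shi, Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five, arXiv:2609.23685.

\bibitem{CCG} A. Castro, D. C\'ordoba, F. Gancedo, Singularity formations for a surface wave model, \emph{Nonlinearity} 23 (2010).

\bibitem{FL} R. L. Frank, E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\RR$, \emph{Acta Math.} 210 (2013).

\bibitem{Hen} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, \emph{Proc. Amer. Math. Soc.} 118 (1993).

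\bibitem{Hur} V. M. Hur, Wave breaking in the Whitham equation, \emph{Adv. Math.} 317 (2017).

\bibitem{KMR} C. E. Kenig, Y. Martel, L. Robbiano, Local well-posedness and blow-up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin--Ono equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).

\bibitem{KS} C. Klein, J.-C. Saut, A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation, \emph{Phys. D} 295--296 (2015).

\bibitem{KSW} C. Klein, J.-C. Saut, Y. Wang, On the modified fractional Korteweg--de Vries and related equations, \emph{Nonlinearity} 35 (2022).

\bibitem{Koch} H. Koch, Self-similar solutions to super-critical gKdV, \emph{Nonlinearity} 28 (2015).

\bibitem{Kwon} S. Kwon, On the fifth-order KdV equation: local well-posedness and lack of uniform continuity of the solution map, \emph{J. Differential Equations} 245 (2008).

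\bibitem{Lan} Y. Lan, Stable self-similar blow-up dynamics for slightly $L^2$-supercritical generalized KdV equations, \emph{Comm. Math. Phys.} 345 (2016).

\bibitem{Li} Z. Li, On stability of self-similar blowup for mass supercritical NLS, arXiv:2304.02078.

\bibitem{LZ} Z. Li, T. Zhou, Finite-time blowup for Keller--Segel--Navier--Stokes system in three dimensions, arXiv:2404.17228.

\bibitem{LPS} F. Linares, D. Pilod, J.-C. Saut, Dispersive perturbations of Burgers and hyperbolic equations I: local theory, \emph{SIAM J. Math. Anal.} 46 (2014).

\bibitem{MM} Y. Martel, F. Merle, Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation, \emph{J. Amer. Math. Soc.} 15 (2002).

\bibitem{MP} Y. Martel, D. Pilod, Construction of a minimal mass blow up solution of the modified Benjamin--Ono equation, \emph{Math. Ann.} 369 (2017).

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \emph{Invent. Math.} 227 (2022).

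\bibitem{MPV} L. Molinet, D. Pilod, S. Vento, On well-posedness for some dispersive perturbations of Burgers' equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem{OP} S.-J. Oh, F. Pasqualotto, Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation, \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics I: Functional Analysis}, Academic Press, 1972.

\bibitem{Saut} J.-C. Saut, Sur quelques g\'en\'eralisations de l'\'equation de Korteweg--de Vries, \emph{J. Math. Pures Appl.} 58 (1979).

\end{thebibliography}

\end{document}
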